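\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cC}{\mathcal{C}}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\begin{document}

\title[A Bethe--Sommerfeld theorem for band spectrum singularities]
{A Bethe--Sommerfeld Theorem for Band Spectrum Singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that if a smooth periodic potential on $\R^3$ has a mirror or glide
symmetry, then all but finitely many pairs of consecutive dispersion surfaces of
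$-\Delta+V$ intersect, and do so along curves. No smallness or genericity is
assumed, and the number of exceptional pairs is bounded in terms of the lattice
and a norm of $V$. This covers every invariant potential for 160 of the 230 space
groups. For these potentials it strengthens the Bethe--Sommerfeld theorem: high
bands meet at a common quasi-momentum, and not just at a common energy. The
symmetry assumption cannot be dropped. For every lattice in every dimension, and
every $N$, we construct arbitrarily small potentials whose first $N$ dispersion
surfaces have no intersection at all.
\end{abstract}

\maketitle

\section{Introduction}

The motion of an electron in a crystal is governed by the Schr\"odinger equation
\[
 i\partial_t\psi=H\psi,\qquad H=-\Delta+V,
\]
where $V\in C^\infty(\R^d,\R)$ is periodic with respect to a lattice $\Lambda$.
Its solutions are superpositions of Floquet--Bloch modes. These are the
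eigenfunctions of $H$ on the spaces
\[
 L^2_k=\big\{f\in L^2_{\rm loc}(\R^d):\ f(x+v)=e^{ik\cdot v}f(x),\ v\in\Lambda\big\},
 \qquad k\in\R^d.
\]
The corresponding eigenvalues $\mu_1(k)\le\mu_2(k)\le\cdots$, seen as functions
of $k$, are the \emph{dispersion surfaces} of $H$. Two consecutive surfaces can be
separated in two different senses:
\begin{itemize}
\item by a \emph{spectral gap}, if $\max\mu_n<\min\mu_{n+1}$;
\item by a \emph{direct gap}, if $\mu_n(k)<\mu_{n+1}(k)$ for every $k$.
\end{itemize}
The second notion is weaker, and it is the one used in band topology and in the
adiabatic theory of wavepackets. A direct gap makes the first $n$ bands a smooth
vector bundle over the Brillouin zone. When it closes, $H$ has a \emph{band
spectrum singularity}, such as a Dirac point, a Weyl point or a nodal line.

For $d\ge2$ there are only finitely many spectral gaps. This was conjectured by
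Bethe and Sommerfeld, and proved by Skriganov \cite{Sk85} for $d=3$ and by
Parnovski \cite{Pa08} in all dimensions. It says nothing about singularities,
since two surfaces can have overlapping ranges without touching.

Existence theorems for singularities have a different form. Fefferman--Weinstein
\cite{FW12} constructed Dirac points for honeycomb potentials. Drouot--Lyman
\cite{DL24} turned their method into a general framework, and used it to produce
up to three singularities for each of the three cubic lattices. These results
follow finitely many eigenvalues at a vertex of the Brillouin zone, and they
exclude some potentials and some coupling constants. They leave a basic question
unanswered: \emph{in a given three-dimensional crystal, how many of the direct
gaps are closed?} We show that in the presence of a reflection, all but finitely
many are.

\subsection{Main results}
The only symmetry that we need is the following.

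\begin{definition}\label{def:mirror}
A \emph{mirror or glide symmetry} of a $\Lambda$-periodic potential $V$ on $\R^3$
is a map $\sigma(x)=Sx+\tau$, with $S$ the orthogonal reflection in a plane $F$
through the origin, such that
\[
 S\Lambda=\Lambda,\qquad \tau+S\tau\in\Lambda,\qquad V\circ\sigma=V.
\]
We call $F$ the \emph{mirror plane}.
\end{definition}

The first two conditions hold automatically if $\sigma$ belongs to a space group
with translation lattice $\Lambda$. For $k\in F$, the operator
\begin{equation}\label{eq:J}
 J\phi(x)=e^{-ik\cdot\tau}\phi(Sx+\tau)
\end{equation}
is a unitary involution of $L^2_k$ that commutes with $H$. The eigenvalues of $H$
therefore split into \emph{even} ones $\mu^+_1(k)\le\mu^+_2(k)\le\cdots$, on
$\ker(J-1)$, and \emph{odd} ones $\mu^-_1(k)\le\mu^-_2(k)\le\cdots$, on
$\ker(J+1)$. We measure the size of $V=\sum_{c\in\Lambda^*}V_ce^{ic\cdot x}$,
where $\Lambda^*$ is the dual lattice, by
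\[
 \|V\|_*=\sum_{c\in\Lambda^*\setminus\{0\}}(1+|c|)^{200}|V_c|.
\]
We have not tried to optimize any exponent.

\begin{theorem}\label{thm:1}
For every lattice $\Lambda\subset\R^3$ there are $C_\Lambda,c_\Lambda>0$ with the
following property. Let $V\in C^\infty(\R^3,\R)$ be any $\Lambda$-periodic
potential with a mirror or glide symmetry, and let
\[
 n\ \ge\ C_\Lambda\,(1+\|V\|_*)^{750}.
\]
Then:
\begin{itemize}
\item[(i)] $\mu_n(k)=\mu_{n+1}(k)$ for all $k$ on some real-analytic arc in the
mirror plane $F$.
\item[(ii)] More precisely, there are at least $c_\Lambda n^{1/6}$ pairs $(p,q)$
with $p+q=n+1$ such that $\mu^+_p-\mu^-_q$ takes both positive and negative
values on $F$. For each of them, the set $\{k\in F:\mu_p^+(k)=\mu^-_q(k)\}$
disconnects $F$, contains a real-analytic arc, and is contained in
$\{\mu_n=\mu_{n+1}\}$.
\end{itemize}
\end{theorem}

The sign changes in (ii) make each of these crossings stable under bounded
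periodic perturbations that are small enough and preserve $\sigma$.

The space groups whose point group contains no reflection are the 65 Sohncke
groups and $P\bar1$, $P\bar3$, $R\bar3$, $P\bar4$, $I\bar4$. Theorem \ref{thm:1}
applies to the other 160. They include the groups of the three cubic lattices,
and those of diamond, zinc blende, wurtzite and graphite.

\begin{corollary}\label{cor:1}
Let $V\in C^\infty(\R^3,\R)$ be invariant under one of these 160 space groups.
For every $z\in\R$, the operator $H_z=-\Delta+zV$ has at most
$C_\Lambda(1+|z|\,\|V\|_*)^{750}$ direct gaps. Above the last of them, the
dispersion surfaces form a single connected set.
\end{corollary}

In particular, every operator considered in \cite[Theorem 2]{DL24} has
singularities between all but finitely many consecutive bands, with no exceptional
potentials and no exceptional couplings.

It is natural to suspect that symmetry is irrelevant here. Eigenvalue crossings
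have codimension three \cite{vNW29}, there are three parameters, and the free
dispersion surfaces intersect abundantly. Our second result shows that Theorem
\ref{thm:1} is nevertheless false without symmetry. Crossings can be avoided in
any dimension, however many parameters are available.

\begin{theorem}\label{thm:2}
Let $d\ge1$, let $\Lambda\subset\R^d$ be a lattice and let $N\ge1$. There is a
nonzero real $\Lambda$-periodic trigonometric polynomial $V$ such that, whenever
$z\in\R$ and $0<|z|\,\|V\|_\infty\le1$, the dispersion surfaces of
$H_z=-\Delta+zV$ satisfy
\[
 \mu_1(k)<\mu_2(k)<\cdots<\mu_{N+1}(k)\qquad\text{for all }k\in\R^d.
\]
\end{theorem}

Letting $z\to0$, we see that among general potentials the number of direct gaps
is unbounded on every neighborhood of $0$ in $C^\infty$.

\subsection{Proofs}
Let $N_\pm(k,\lambda)$ count the even and odd eigenvalues up to $\lambda$. If
$\mu_n$ and $\mu_{n+1}$ did not meet on $F$, then $N_+-N_-$, evaluated at
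$\lambda=\mu_n(k)$, would be independent of $k\in F$. We show that it varies by at
least a multiple of $R^{1/2}$, where $R\asymp n^{1/3}$ is the radius of the Fermi
sphere. There are four steps.
\begin{itemize}
\item[\textbf{1.}] When $V=0$, a plane wave and its mirror image cancel in
$N_+-N_-$. What remains is a signed count of lattice points in a disk of radius
$R$. It fluctuates by $R^{1/2}$ as the center $k$ moves (Lemma \ref{lem:signal}).
\item[\textbf{2.}] For most $k\in F$, the $n$-th free eigenvalue is close to $R^2$
(Lemma \ref{lem:window}).
\item[\textbf{3.}] For most $k\in F$, only $O(R^{0.49})$ free eigenvalues lie within
$R^{-0.9}$ of the $n$-th one (Lemma \ref{lem:cluster}).
\item[\textbf{4.}] For most $k\in F$, the potential changes $N_\pm$ no more than an
energy shift of $R^{-0.9}$ would, up to an error $R^{0.49}$
(Lemma \ref{lem:perturb}).
\end{itemize}
The fluctuation $R^{1/2}$ is small: a window of width $\|V\|_\infty$ typically
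contains about $R$ eigenvalues, so min-max alone is of no use. The main difficulty
is Step 3. It must hold for \emph{each} $n$, at an energy that moves with $k$, and
a union bound over energies is too weak. We use instead the concavity of the sum
of the first $n$ eigenvalues. A cluster at level $n$ forces a large second
difference of this sum, and periodicity fixes the average of that second
difference exactly.

Theorem \ref{thm:2} rests on a virial identity. We choose $V$ increasing along an
irrational direction, except near the lattice points. The identity then prevents
low-lying Floquet--Bloch modes from vanishing at the origin, so the eigenspaces
are one-dimensional.

\subsection{Relation to existing work}
Besides \cite{FW12,DL24}, singularities of continuum operators were constructed
in \cite{BC18,GZZ22}. Recently Lyman--Weinstein \cite{LW26} obtained Weyl points
by adding a magnetic field to a cubic example of \cite{DL24}. These works
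describe the local shape of a few singularities, which we do not attempt.
Guo--Zworski \cite[\S5]{GZ26} found infinite chains of intersecting bands in a
specific two-dimensional model with a small cosine potential. It is classical
that screw and glide symmetries tie bands together in groups \cite{MZ99}, but
these groups have bounded size. We know of no earlier result that bounds the number
of direct gaps for every potential with a given space group.

The use of the numbers of even and odd bands to protect nodal lines is standard
in physics \cite{CS14,FCKF15}. Step 1 is a signed version of Kendall's mean-square
computation \cite{Ke48}. Fourier coefficients of counting functions have been used
in the Bethe--Sommerfeld problem since Dahlberg--Trubowitz \cite{DT82}. Step 4 is
one step of the gauge transform method of Sobolev and Parnovski--Sobolev
\cite{So05,PS10}. The identity behind Step 3 is a finite-difference form of the
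$f$-sum rule. The potential in Theorem \ref{thm:2} is a continuum relative of the
monotone potentials of quasi-periodic theory \cite{JK19}. The contributions of
this paper are the link between the circle problem and band crossings, the
cluster bound at a prescribed level, and the virial construction. We refer to
\cite{Ku16} for background.

\subsection{Future projects}
Theorems \ref{thm:1} and \ref{thm:2} settle the existence of a uniform bound on
the number of direct gaps for 161 space groups: there is one for the 160 groups
above, and there is none for $P1$. We do not decide the other 69. Their nontrivial
point symmetries fix at most a line, and the analogue of the count in Step 1 then has bounded
fluctuations. Also, the potential in Theorem \ref{thm:2} depends on $N$. We do not
know whether a single smooth potential on $\R^3$ can have infinitely many direct
gaps.

\section{Dispersion surfaces on a mirror plane}\label{sec:2}

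In \S\ref{sec:2}, \S\ref{sec:3} and the appendix, $d=3$ and $V$ is as in Theorem
\ref{thm:1}. Adding a constant, we assume that $V$ has mean zero. All constants, and the
meaning of ``$R$ large'', depend only on $\Lambda$. A priori they depend on $S$ as
well, but only finitely many reflections preserve $\Lambda$.

\subsection{Floquet--Bloch theory}\label{sec:2.1}
Choose coordinates in which $F=\{x_3=0\}$, and write $\xi'$ for the projection of
$\xi$ on $F$. The dual lattice $\Lambda^*=\{b:b\cdot\Lambda\subset2\pi\Z\}$ is
preserved by $S$, so $b\pm Sb\in\Lambda^*$ for $b\in\Lambda^*$. Consequently:
\begin{itemize}
\item $\Gamma=\Lambda^*\cap F$ is a lattice in $F$, and $b'\in\frac12\Gamma$ for
every $b\in\Lambda^*$;
\item the heights $b_3$ form a group $\eta\Z$ with $\eta>0$, and the points of
$\Lambda^*$ of a given height form a coset of $\Gamma$.
\end{itemize}
The analogous statements hold for $\Lambda$.

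We normalize the measure of $\R^3/\Lambda$ to be one. For $k\in F$, the plane
waves $e_\xi=e^{i\xi\cdot x}$, $\xi\in k+\Lambda^*$, form an orthonormal basis of
$L^2_k$, and
\begin{equation}\label{eq:Jplane}
 -\Delta e_\xi=|\xi|^2e_\xi,\qquad Je_\xi=e^{i(\xi-k)\cdot\tau}e_{S\xi},
 \qquad V_{Sc}=e^{ic\cdot\tau}V_c .
\end{equation}
Conjugation by $e^{ik\cdot x}$ turns $H$ into $(-i\nabla+k)^2+V$ on $L^2_0$, and
$J$ into the $k$-independent operator $u\mapsto u\circ\sigma$. Hence the functions
$\mu^\pm_p$ are continuous on $F$. By analytic perturbation theory
\cite[Ch.~VII]{Ka95}, each is locally one of the ordered eigenvalues of a finite
Hermitian matrix that depends real-analytically on $k$.

Set $N_\pm(k,\lambda)=\#\{p:\mu^\pm_p(k)\le\lambda\}$. A superscript $0$ refers to
$V=0$, and $N^0=N^0_++N^0_-$. The difference $N^0_+-N^0_-$ is the trace of $J$ on
the span of the $e_\xi$ with $|\xi|^2\le\lambda$. By \eqref{eq:Jplane}, only the
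momenta $\xi\in F$ contribute:
\begin{equation}\label{eq:index}
 N^0_+(k,\lambda)-N^0_-(k,\lambda)=\chi(k,\lambda)
 :=\sum_{b\in\Gamma}e^{ib\cdot\tau}\,\one_{|k+b|^2\le\lambda}.
\end{equation}
Here $e^{ib\cdot\tau}=\pm1$, because $2\tau'=\tau+S\tau\in\Lambda$.

\subsection{Averaging over the mirror plane}
All the functions of $k$ introduced so far are $2\Gamma$-periodic. We write $\PP$
for the normalized Lebesgue measure on the torus $F/2\Gamma$, and $\EE$ for the
corresponding average. For measurable $f\ge0$, unfolding each coset of $\Gamma$
gives
\begin{equation}\label{eq:unfold}
 \EE\sum_{\xi\in k+\Lambda^*}f(\xi)
 =\frac1{|F/\Gamma|}\sum_{h\in\eta\Z}\int_Ff(\xi',h)\,d\xi'.
\end{equation}
For $c\in\Lambda^*$, the energy difference between $e_{\xi+c}$ and $e_\xi$ is
\[
 \delta_c(\xi)=|\xi+c|^2-|\xi|^2=2c\cdot\xi+|c|^2 .
\]
The following estimate is proved in the appendix.

\begin{lemma}\label{lem:count}
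Let $c\in\Lambda^*\setminus\{0\}$, $\lambda\in\R$, $t>0$ and $W\ge1$. Then
\[
 \EE\,\#\big\{\xi\in k+\Lambda^*:\ \big||\xi|^2-\lambda\big|\le W,\
 |\delta_c(\xi)|\le t\big\}\le
 \begin{cases}CtW/|c'|&\text{if }c'\ne0,\\ C(1+t)W&\text{if }c'=0.\end{cases}
\]
\end{lemma}

\subsection{Strategy}
Given $n$, define $R$ by $n=\omega R^3$, where $\omega=4\pi/(3|\R^3/\Lambda^*|)$.
We fix the scales
\begin{equation}\label{eq:scales}
 W=R^{0.005},\qquad M=\lfloor R^{0.49}\rfloor,\qquad w=R^{-0.9}.
\end{equation}
If $C_\Lambda$ is large enough, the assumption on $n$ in Theorem \ref{thm:1}
implies that $R$ is large and that
\begin{equation}\label{eq:small}
 \|V\|_*\le R^{0.004}.
\end{equation}
We say that a property holds \emph{for most $k$} if it holds outside a subset of
$F/2\Gamma$ of measure at most $CR^{-0.01}\log R$.

The proof relies on four lemmas, valid for $R$ large and proved in
\S\ref{sec:3}. The first provides the fluctuation.

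\begin{lemma}\label{lem:signal}
There are $c_0,\varepsilon_0>0$ such that every set $\Omega\subset F/2\Gamma$
with $\PP(\Omega)\ge1-\varepsilon_0$ contains points $k_0,k_1$ with
\[
 \chi(k_1,R^2)-\chi(k_0,R^2)\ge c_0R^{1/2}.
\]
\end{lemma}

The next two describe the free spectrum near its $n$-th eigenvalue.

\begin{lemma}\label{lem:window}
For most $k$, we have $R^2-W\le\mu^0_{n-2M}(k)\le\mu^0_{n+2M}(k)\le R^2+W$.
\end{lemma}

\begin{lemma}\label{lem:cluster}
For most $k$, the energy $\lambda=\mu^0_n(k)$ satisfies
\[
 n-2M\le N^0(k,\lambda-w)\le N^0(k,\lambda+w)\le n+2M .
\]
\end{lemma}

Only the last lemma involves the potential.

\begin{lemma}\label{lem:perturb}
Assume \eqref{eq:small}. For most $k$, we have simultaneously for all
$\lambda\in[R^2-W,R^2+W]$ and both signs
\[
 N^0_\pm(k,\lambda-w)-M\le N_\pm(k,\lambda)\le N^0_\pm(k,\lambda+w)+M .
\]
\end{lemma}

\subsection{Proof of Theorem \ref{thm:1}}
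Let $\Omega$ be the set of $k$ for which the conclusions of Lemmas
\ref{lem:window}--\ref{lem:perturb} hold and, in addition,
\begin{equation}\label{eq:annulus}
 \#\big\{\xi\in k+\Gamma:\ \big||\xi|^2-R^2\big|\le W\big\}\le M .
\end{equation}
The left side of \eqref{eq:annulus} has average $2\pi W/|F/\Gamma|$, so
\eqref{eq:annulus} holds for most $k$ by Markov's inequality. Thus
$\PP(\Omega)\ge1-\varepsilon_0$ for $R$ large.

{\it (1) The numbers of even and odd eigenvalues.}
Let $k\in\Omega$ and $\lambda_k=\mu^0_n(k)$. By Lemma \ref{lem:window},
$|\lambda_k-R^2|\le W$. By Lemma \ref{lem:cluster}, each of the nondecreasing
functions $N^0_\pm(k,\cdot)$ grows by at most $4M$ between $\lambda_k-w$ and
$\lambda_k+w$. Lemmas \ref{lem:perturb} and \ref{lem:cluster} and the bound
\eqref{eq:annulus} then give, respectively,
\[
 |N_\pm-N^0_\pm|(k,\lambda_k)\le5M,\qquad |N^0(k,\lambda_k)-n|\le2M,\qquad
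 |\chi(k,\lambda_k)-\chi(k,R^2)|\le M .
\]
Since $2N^0_\pm=N^0\pm\chi$ by \eqref{eq:index}, we obtain
\begin{equation}\label{eq:main}
 \big|2N_\pm(k,\lambda_k)-n\mp\chi(k,R^2)\big|\le13M,\qquad k\in\Omega .
\end{equation}

{\it (2) Sign changes.}
Take $k_0,k_1\in\Omega$ as in Lemma \ref{lem:signal}. Let $p$ be an integer with
\[
 \chi(k_0,R^2)+15M\le2p-n\le\chi(k_1,R^2)-15M,
\]
and set $q=n+1-p$. Since $M=o(R^{1/2})$, there are at least
$c_0R^{1/2}/4\ge c_\Lambda n^{1/6}$ such integers. By \eqref{eq:main},
\[
 N_+(k_0,\lambda_{k_0})<p,\quad N_-(k_0,\lambda_{k_0})\ge q,\qquad
 N_+(k_1,\lambda_{k_1})\ge p,\quad N_-(k_1,\lambda_{k_1})<q .
\]
In particular $p,q\ge1$, and
\[
 \mu^-_q(k_0)\le\lambda_{k_0}<\mu^+_p(k_0),\qquad
 \mu^+_p(k_1)\le\lambda_{k_1}<\mu^-_q(k_1).
\]
So $\mu^+_p-\mu^-_q$ takes both signs, and its zero set $Z$ disconnects $F$.

{\it (3) The zero set.}
Suppose that $\mu^+_p(k)=\mu^-_q(k)=\lambda$. Then at most $p+q-2=n-1$ eigenvalues
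are less than $\lambda$, and at least $p+q=n+1$ are less than or equal to
$\lambda$. Hence $\mu_n(k)=\mu_{n+1}(k)$.

Finally, the ordered eigenvalues of a Hermitian matrix are semialgebraic functions
of its entries. By \S\ref{sec:2.1}, $Z$ is therefore semianalytic. A semianalytic
set is a locally finite union of connected analytic submanifolds
\cite[\S2]{BM88}. If $Z$ contained no analytic arc, it would be locally finite and
could not disconnect the plane. This proves (ii), and (i) follows. \qed

\medskip
Corollary \ref{cor:1} is Theorem \ref{thm:1} applied to $zV$.

\section{Proofs of Lemmas \ref{lem:signal}--\ref{lem:perturb}}\label{sec:3}

\subsection{The circle problem on the mirror plane}

\begin{proof}[Proof of Lemma \ref{lem:signal}]
Write $\chi=\chi(\cdot,R^2)$ and $\Gamma^\circ=\{y\in F:y\cdot\Gamma\subset2\pi\Z\}$.
The characters of $F/2\Gamma$ are the $e^{ik\cdot y}$ with
$y\in\frac12\Gamma^\circ$. Splitting \eqref{eq:index} into cosets of $2\Gamma$ and
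unfolding, we find
\[
 a_y:=\EE\big[\chi\,e^{-ik\cdot y}\big]
 =\frac1{4|F/\Gamma|}\sum_{\beta\in\Gamma/2\Gamma}e^{i\beta\cdot(\tau+y)}
 \int_{\xi\in F,\ |\xi|\le R}e^{-i\xi\cdot y}\,d\xi .
\]
Since $2\tau'\in\Gamma^\circ$, the sum over $\beta$ equals $4$ if
$y\in Y:=\tau'+\Gamma^\circ$, and $0$ otherwise. For $y\in Y\setminus\{0\}$, the
asymptotics of the Bessel function $J_1$ give
\begin{equation}\label{eq:bessel}
 a_y=\frac{2\pi R\,J_1(R|y|)}{|F/\Gamma|\,|y|}
 =\frac{\sqrt{8\pi R}}{|F/\Gamma|\,|y|^{3/2}}
 \Big(\cos\big(R|y|-\tfrac{3\pi}4\big)+O(R^{-1})\Big).
\end{equation}
As $\sum_{y\ne0}|y|^{-3}<\infty$, Parseval's identity yields
\begin{equation}\label{eq:var}
 \EE|\chi-\EE\chi|^2\le CR .
\end{equation}

Let $y_0$ be a shortest nonzero element of $Y$. There are at most four
possibilities for $Y$, so $|y_0|$ is bounded above and below in terms of $\Lambda$.
Since $2y_0\in\Gamma^\circ$, we also have $3y_0\in Y$. The periodic functions
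$\cos(t-\frac{3\pi}4)$ and $\cos(3t-\frac{3\pi}4)$ have no common zero: the first
vanishes when $t\in\frac\pi4+\pi\Z$, and there the second equals $\pm1$. Hence
there is $c_0>0$ such that, for every large $R$,
\[
 |a_y|\ge3c_0R^{1/2}\qquad\text{for $y=y_0$ or $y=3y_0$.}
\]

Assume $\varepsilon_0\le1/2$. By \eqref{eq:var}, $\chi$ takes at some point of
$\Omega$ a value $a$ with $|a-\EE\chi|\le CR^{1/2}$. Then $\EE|\chi-a|^2\le CR$. If
the lemma failed, we would have $|\chi-a|<c_0R^{1/2}$ on $\Omega$. The
Cauchy--Schwarz inequality on the complement of $\Omega$ would give
\[
 3c_0R^{1/2}\le\big|\EE\big[(\chi-a)e^{-ik\cdot y}\big]\big|\le\EE|\chi-a|
 \le c_0R^{1/2}+C\varepsilon_0^{1/2}R^{1/2}.
\]
This is false if $\varepsilon_0$ is small enough.
\end{proof}

\subsection{The position of the \texorpdfstring{$n$}{n}-th free eigenvalue}

\begin{proof}[Proof of Lemma \ref{lem:window}]
We first show that for $r\ge2$,
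\begin{equation}\label{eq:varN}
 \EE\big|N^0(k,r^2)-\omega r^3\big|^2\le Cr^2\log r .
\end{equation}
Let $\varphi\ge0$ be a smooth function on $\R^3$ with integral one, supported in
the unit ball, and set $\varphi_r=r^3\varphi(r\,\cdot)$. Let $B_s$ be the closed ball of
radius $s$ centered at $0$. Then $N^0(k,r^2)$ lies between the values at
$s=r\pm1/r$ of
\[
 \sum_{b\in\Lambda^*}(\one_{B_s}*\varphi_r)(k+b)
 =\omega s^3+\frac1{|\R^3/\Lambda^*|}\sum_{v\in\Lambda\setminus\{0\}}
 \widehat{\one_{B_s}}(v)\,\widehat\varphi(v/r)\,e^{ik\cdot v},
\]
where we used Poisson summation. For these $s$ we have
$\omega s^3=\omega r^3+O(r)$, and
\[
 \big|\widehat{\one_{B_s}}(v)\big|
 =4\pi\,\frac{\big|\sin(s|v|)-s|v|\cos(s|v|)\big|}{|v|^3}\le\frac{Cr}{|v|^2}.
\]
For $k\in F$ we have $e^{ik\cdot v}=e^{ik\cdot v'}$. The projections $v'$ form a
lattice in $F$, and they define distinct characters of $F/2\Gamma$. The $v$ with a
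given projection form a coset of the rank-one lattice $\Lambda\cap F^\perp$.
Summing over this coset, we see that the coefficient of $e^{ik\cdot v'}$ is at most
\[
 Cr\,(1+|v'|)^{-1}(1+|v'|/r)^{-1}.
\]
The squares of these numbers add up to at most $Cr^2\log r$. This proves
\eqref{eq:varN}.

Now take $r^2=R^2\pm W$. Then $\pm(\omega r^3-n)\ge cRW$, and $M=o(RW)$. By
\eqref{eq:varN} and Chebyshev's inequality,
\[
 N^0(k,R^2-W)<n-2M\qquad\text{and}\qquad N^0(k,R^2+W)\ge n+2M
\]
outside a set of measure at most $CW^{-2}\log R=CR^{-0.01}\log R$.
\end{proof}

\subsection{Absence of clusters at a prescribed level}

\begin{proof}[Proof of Lemma \ref{lem:cluster}]
Fix $j\in\{n-M,n+M\}$. It suffices to show that
$\mu^0_{j+M}(k)-\mu^0_{j-M+1}(k)>w$ for most $k$. Indeed, the two choices of $j$
then give $\mu^0_{n-2M+1}<\mu^0_n-w$ and $\mu^0_{n+2M}>\mu^0_n+w$.

Call $k$ \emph{clustered} if the conclusion of Lemma \ref{lem:window} holds and
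$\mu^0_{j+M}(k)-\mu^0_{j-M+1}(k)\le w$. We must bound the measure of the set of
clustered $k$. For such a $k$, list the points of $k+\Lambda^*$ in order of
increasing length. Let $\cC_0$ consist of the first $j-M$ points, and $\cC$ of the
next $2M$. For a unit vector $e\in F$, let $\cC_+$ consist of the $M$ points of
$\cC$ with the largest values of $\xi\cdot e$, and $\cC_-$ of the other $M$.
Ties are broken arbitrarily. The spread of the velocities in the cluster is
\[
 \Delta_e=\sum_{\xi\in\cC_+}\xi\cdot e-\sum_{\xi\in\cC_-}\xi\cdot e
 =\sum_{\xi\in\cC}|\xi\cdot e-m_e|,
\]
where $m_e$ is a median of the numbers $\xi\cdot e$, $\xi\in\cC$. Set
$\rho=R^{0.85}$, and let $e$ range over the two coordinate vectors of $F$.

{\it (1) Clusters with large spread.}
The function
\[
 \Sigma(k)=\mu^0_1(k)+\cdots+\mu^0_j(k)
 =\min_{A\subset\Lambda^*,\ \#A=j}\ \sum_{b\in A}|k+b|^2
\]
is $\Lambda^*$-periodic. With $t=w/\rho$, define for all $k\in F$
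\[
 G_e(k)=2\Sigma(k)+2jt^2-\Sigma(k+te)-\Sigma(k-te).
\]
Using at $k\pm te$ a set $A$ that is optimal at $k$ shows that $G_e\ge0$. By
translation invariance of $\PP$,
\begin{equation}\label{eq:sumrule}
 \EE\,G_e=2jt^2 .
\end{equation}

If $k$ is clustered, there are better choices. We use the lattice vectors
corresponding to $\cC_0\cup\cC_-$ at $k+te$, and those corresponding to
$\cC_0\cup\cC_+$ at $k-te$. This gives
\[
 \Sigma(k+te)+\Sigma(k-te)\le
 2\sum_{\xi\in\cC_0}|\xi|^2+\sum_{\xi\in\cC}|\xi|^2-2t\Delta_e+2jt^2 .
\]
The energies in $\cC$ differ by at most $w$, so
\[
 2\Sigma(k)\ge2\sum_{\xi\in\cC_0}|\xi|^2+\sum_{\xi\in\cC}|\xi|^2-Mw .
\]
Therefore $G_e(k)\ge2t\Delta_e-Mw$. If $\Delta_e\ge M\rho$, then $G_e(k)\ge Mw$.
By \eqref{eq:sumrule} and Markov's inequality, this confines $k$ to a set of
measure at most
\[
 \frac{2jt^2}{Mw}=\frac{2jw}{M\rho^2}\le CR^{3-0.9-0.49-1.7}=CR^{-0.09}.
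\]

{\it (2) Clusters with small spread.}
Suppose now that $k$ is clustered and that $\Delta_e<M\rho$ for both coordinate
vectors. For each of them, fewer than $M/2$ points of $\cC$ satisfy
$|\xi\cdot e-m_e|>2\rho$. Hence at least $M$ points of $\cC$ project into a square
of side $4\rho$ in $F$.

If two points of $\cC$ have the same projection, their heights
$h,\tilde h\in\eta\Z$ satisfy $|h^2-\tilde h^2|\le w<\eta^2$, so $\tilde h=\pm h$.
Thus each point shares its projection with at most one other. It follows that
there are at least $M(M-2)$ pairs $(\xi,c)\in(k+\Lambda^*)\times\Lambda^*$ with
\[
 \big||\xi|^2-R^2\big|\le W,\qquad|\delta_c(\xi)|\le w,\qquad
 0<|c'|\le6\rho,\qquad|c_3|\le3R .
\]
By Lemma \ref{lem:count}, the average number of such pairs is at most
\[
 CwW\sum_{0<|c'|\le6\rho,\ |c_3|\le3R}\frac1{|c'|}\le CwW\rho R=CR^{0.955}.
\]
By Markov's inequality, $k$ lies in a set of measure at most
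$CR^{0.955}/M^2\le CR^{-0.025}$.

Together with Lemma \ref{lem:window}, the two cases prove the claim.
\end{proof}

\subsection{The effect of the potential}

\begin{proof}[Proof of Lemma \ref{lem:perturb}]
Fix $k\in F$, and set $H_0=-\Delta$ and $D=R^{0.46}$. In this proof, sums over $c$
run over $c\in\Lambda^*$ with $0<|c|\le W$. The truncated potential
$V^\flat=\sum_cV_ce^{ic\cdot x}$ commutes with $J$. By \eqref{eq:small},
\begin{equation}\label{eq:tail}
 \|V-V^\flat\|_\infty\le W^{-200}\|V\|_*\le R^{-0.996}\le w/2 .
\end{equation}

{\it (1) Removing the non-resonant part.}
For a bounded function $a$ on $\R^3$, define $T_c[a]e_\xi=a(\xi)e_{\xi+c}$. Fix a
smooth even function $\theta:\R\to[0,1]$ that equals $0$ on $[-1,1]$ and $1$
outside $[-2,2]$. The function $f(s)=\theta(s/D)/s$ is odd, with $|f|\le D^{-1}$
and $|f'|\le CD^{-2}$. Set
\[
 B=\sum_cV_c\,T_c[\theta(\delta_c/D)],\qquad X=-\sum_cV_c\,T_c[f(\delta_c)] .
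\]
Since $V_{-c}=\overline{V_c}$ and $\delta_{-c}(\xi+c)=-\delta_c(\xi)$, we have
$B^*=B$ and $X^*=-X$. Both operators commute with $J$, by \eqref{eq:Jplane} and
the identity $\delta_{Sc}(S\xi)=\delta_c(\xi)$. The operator $X$ is bounded on the
domain of $H_0$, and $[H_0,X]=-B$. Therefore
\[
 e^{-X}H_0e^X=H_0-\int_0^1e^{-sX}Be^{sX}\,ds .
\]
The operators $e^{sX}$ are unitary, so
\begin{equation}\label{eq:gauge}
 \big\|e^{-X}(H_0+V^\flat)e^X-H_1\big\|\le\|[V^\flat,X]\|+\|[B,X]\|,
 \qquad H_1:=H_0+V^\flat-B .
\end{equation}

To bound the commutators, observe that
\[
 \big[T_c[a],T_{\tilde c}[\tilde a]\big]
 =T_{c+\tilde c}\Big[\big(a(\cdot+\tilde c)-a\big)\tilde a
 -a\big(\tilde a(\cdot+c)-\tilde a\big)\Big],
 \qquad\delta_c(\xi+\tilde c)-\delta_c(\xi)=2c\cdot\tilde c .
\]
Take $\tilde a=f(\delta_{\tilde c})$, and either $a=1$ or $a=\theta(\delta_c/D)$.
In both cases the commutator has norm at most $C|c|\,|\tilde c|\,D^{-2}$. The right
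side of \eqref{eq:gauge} is thus at most
$C\|V\|_*^2D^{-2}\le CR^{-0.912}\le w/2$. With \eqref{eq:tail}, we conclude that
\[
 \|e^{-X}He^X-H_1\|\le w .
\]
All these operators commute with $J$. If $N^1_\pm$ denote the counting functions of
$H_1$ on $\ker(J\mp1)$, the min-max principle gives
\begin{equation}\label{eq:N1}
 N^1_\pm(k,\lambda-w)\le N_\pm(k,\lambda)\le N^1_\pm(k,\lambda+w).
\end{equation}

{\it (2) Counting the resonant states.}
Let
\[
 \cR=\big\{\xi\in k+\Lambda^*:\ |\delta_c(\xi)|\le2D\text{ for some }
 c\in\Lambda^*\text{ with }0<|c|\le W\big\}.
\]
This set is invariant under $S$. The operator $V^\flat-B$ couples $e_\xi$ to
$e_{\xi+c}$ only if $|\delta_c(\xi)|\le2D$, and in that case both $\xi$ and $\xi+c$
belong to $\cR$. Hence the closed span of $\{e_\xi:\xi\in\cR\}$ reduces $H_0$,
$H_1$ and $J$, and $H_1=H_0$ on its orthogonal complement. On the span itself we
apply the min-max principle with the bound $\|V^\flat-B\|\le\|V\|_*\le W$. For
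$|\nu-R^2|\le2W$, this gives
\begin{equation}\label{eq:r}
 |N^1_\pm(k,\nu)-N^0_\pm(k,\nu)|\le r(k)
 :=\#\big\{\xi\in\cR:\ \big||\xi|^2-R^2\big|\le3W\big\}.
\end{equation}
There are at most $CW^3$ vectors $c$, and the nonzero $|c'|$ are bounded below. By
Lemma \ref{lem:count},
\[
 \EE\,r\le CW^3\cdot DW=CR^{0.48}.
\]
So $r(k)\le M$ outside a set of measure at most $CR^{-0.01}$. The lemma follows
from \eqref{eq:N1} and \eqref{eq:r} with $\nu=\lambda\pm w$.
\end{proof}

\section{Schr\"odinger operators without low-lying singularities}\label{sec:4}

In this section we prove Theorem \ref{thm:2}. The lattice $\Lambda\subset\R^d$ is
arbitrary, $k_1,\dots,k_d$ is a basis of $\Lambda^*$, and $\langle f\rangle$
denotes the mean of a $\Lambda$-periodic function $f$.

{\it (1) A gradient bound.}
Let $E=1+\max_k\mu^0_N(k)$. Let $U$ be any smooth real periodic potential with
$\|U\|_\infty\le1$. For every $k$, the first $N$ eigenvalues of $-\Delta+U$ on
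$L^2_k$ lie in $[-1,E]$. A corresponding eigenfunction $\phi$ with
$\langle|\phi|^2\rangle=1$ satisfies $|\Delta\phi|\le(E+1)|\phi|$ pointwise, and
$|\phi|$ is periodic. Iterating the interior $W^{2,p}$ estimate for the Laplacian
and the Sobolev embedding, we obtain
\begin{equation}\label{eq:grad}
 \|\nabla\phi\|_\infty\le C_0,
\end{equation}
where $C_0$ depends on $\Lambda$ and $N$, but not on $U$ or $k$.

{\it (2) The potential.}
For an integer $L\ge1$, let $K$ be the multiple of
$\prod_{j=1}^d(1+\cos(k_j\cdot x))^L$ with $\langle K\rangle=1$. It is a
nonnegative trigonometric polynomial. As $L\to\infty$, it converges weakly to the
unit point mass at $0\in\R^d/\Lambda$. Fix $L$ so large that
\begin{equation}\label{eq:K}
 C_0^2\,\big\langle K\dist(\cdot,\Lambda)^2\big\rangle<1 .
\end{equation}
Choose $\alpha\in\R^d$ with $\alpha\cdot c\ne0$ for all
$c\in\Lambda^*\setminus\{0\}$, and set
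\[
 V(x)=-\sum_{c\in\Lambda^*\setminus\{0\}}\frac{K_c}{i\,\alpha\cdot c}\,e^{ic\cdot x},
 \qquad\text{so that}\qquad\alpha\cdot\nabla V=1-K .
\]
This is a nonzero real trigonometric polynomial.

{\it (3) The virial identity.}
Let $0<|z|\,\|V\|_\infty\le1$, $k\in\R^d$ and $j\le N$. Let $\phi\in L^2_k$ be an
eigenfunction of $H_z$ for $\mu=\mu_j(k)$, with $\langle|\phi|^2\rangle=1$.
Differentiating the eigenvalue equation gives
\[
 (H_z-\mu)(\alpha\cdot\nabla\phi)=-z\,(1-K)\,\phi .
\]
The function $\alpha\cdot\nabla\phi$ is smooth and belongs to $L^2_k$, so the left
side is orthogonal to $\phi$. Since $z\ne0$, we deduce that
\begin{equation}\label{eq:virial}
 \langle K|\phi|^2\rangle=\langle|\phi|^2\rangle=1 .
\end{equation}

Suppose that $\phi(0)=0$. Then $\phi$ vanishes on $\Lambda$ by quasiperiodicity,
and \eqref{eq:grad} gives $|\phi(x)|\le C_0\dist(x,\Lambda)$. By \eqref{eq:K},
$\langle K|\phi|^2\rangle<1$, which contradicts \eqref{eq:virial}.

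The linear form $\phi\mapsto\phi(0)$ is therefore injective on the eigenspace of
$\mu_j(k)$. Hence $\mu_j(k)$ is simple for every $j\le N$ and every $k$. This
proves Theorem \ref{thm:2}. \qed

\appendix
\section{Lattice points near a Bragg plane}

\begin{proof}[Proof of Lemma \ref{lem:count}]
By \eqref{eq:unfold}, we must bound the sum over $h\in\eta\Z$ of the area of
\[
 A_h=\big\{\xi'\in F:\ \big||\xi'|^2+h^2-\lambda\big|\le W,\
 |\delta_c(\xi',h)|\le t\big\}.
\]

If $c'=0$, then $\delta_c=2c_3h+c_3^2$ with $|c_3|\ge\eta$. So $A_h$ is empty for
all but $C(1+t)$ heights. Each $A_h$ lies in an annulus or disk of area at most $2\pi W$,
and the bound follows.

If $c'\ne0$, use orthonormal coordinates $\xi'=(x,y)$ with the $x$-axis along $c'$.
Replace $x$ by the variable
\[
 u=\delta_c(\xi',h)=2|c'|x+2c_3h+|c|^2,\qquad dx=\frac{du}{2|c'|}.
\]
For fixed $u$, the coordinate $x$ is an affine function of $h$. Thus
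$|\xi|^2=y^2+q_u(h)$, where $q_u$ is a quadratic polynomial with leading coefficient at
least $1$. Let $m(s)$ be the length of $\{y\in\R:|y^2-s|\le W\}$. Then
\[
 \sum_h|A_h|=\frac1{2|c'|}\int_{-t}^t\ \sum_{h\in\eta\Z}m\big(\lambda-q_u(h)\big)\,du .
\]
The function $m$ is nondecreasing on $(-\infty,W]$, nonincreasing on $[W,\infty)$,
and bounded by $2\sqrt{2W}$. So $h\mapsto m(\lambda-q_u(h))$ has at most four
intervals of monotonicity. Its integral over $\R$ is the area of the elliptic region
$\{(y,h):|y^2+q_u(h)-\lambda|\le W\}$, which is at most $2\pi W$. Comparing the
sum with the integral on each interval, we get
\[
 \sum_{h\in\eta\Z}m\big(\lambda-q_u(h)\big)\le\frac{2\pi W}\eta+C\sqrt W\le CW .
\]
Integrating in $u$ completes the proof.
\end{proof}

\end{document}
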